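# Quantum Amplitude Estimation in Query Depth Two Using the Heisenberg Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amplitude estimation is the source of the quadratic quantum speedup for Monte Carlo simulation and approximate counting. It estimates a probability $a$ to within $\varepsilon$ using $O(1/\varepsilon)$ calls to a state-preparation circuit $U$ and its inverse, but the standard algorithm makes these calls one after another. The best known parallel algorithm, due to Oshio, Wada, and Yamamoto (2025), uses $O(\log(1/\varepsilon))$ layers of calls and $O(\varepsilon^{-1}\log(1/\varepsilon))$ calls in total.

In this paper, we determine the trade-off between depth, width, and error up to constant factors. Our tool is an exact identity for coherent states that converts a probability into a phase. It gives

1. an estimator with error $\varepsilon$ that makes one layer of $(\pi+o(1))/\varepsilon$ calls to $U$, followed by one layer of as many calls to $U^\dagger$, whereas a single layer needs $\Omega(1/\varepsilon^2)$ calls;
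2. the optimal error $\Theta\big(\sqrt{a(1-a)}/(pT)+1/(pT^2)\big)$ for $T\ge2$ layers of $p$ calls, and with it the parallel quantum query complexity of every partial symmetric Boolean function;
3. a four-layer conversion of probability oracles into phase oracles, and a four-layer algorithm that estimates $M$ observables with $\widetilde O(\sqrt M/\varepsilon)$ calls.

## 1. Introduction

Quantum algorithms for Monte Carlo simulation [21] and approximate counting [7] rest on *amplitude estimation*. A circuit $U$ prepares a state, a known measurement accepts it with an unknown probability $a$, and the task is to estimate $a$ to within $\varepsilon$. Sampling takes $\Theta(1/\varepsilon^2)$ runs. Brassard, Høyer, Mosca, and Tapp [7] showed that $O(1/\varepsilon)$ sequential calls to $U$ and $U^\dagger$ suffice. Since $U$ is usually the expensive part of the computation, much work has gone into reducing the number of consecutive calls. If the computation is split into separate runs of depth $T$, the total cost is about $1/(T\varepsilon^2)$ [1, 13, 16], so the speedup disappears at constant depth.

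The question is more delicate when $p$ entangled processors call $U$ at the same time. Unstructured search gains only a factor $\sqrt p$ [28], and Burchard [8] claimed the same for counting. Oshio, Wada, and Yamamoto [23] found an error in that argument. They gave an algorithm of depth $O(1/(p\varepsilon)+\log p)$, and a lower bound of $\Omega(1/(p\varepsilon))$ for constant $a$. To our knowledge, these are the best known bounds. They leave three gaps.

1. **Depth grows with accuracy.** However many processors are available, the depth bound is at least of order $\log(1/\varepsilon)$. The lower bound does not exclude constant depth.
2. **Overhead in the number of calls.** At its smallest depth, the algorithm uses a logarithmic factor more calls than the sequential one.
3. **No dependence on the amplitude.** The error in [7] carries a factor $\sqrt{a(1-a)}$, which is essential for counting with relative error. As noted in [23], the parallel algorithm loses this factor.

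We close all three gaps (Theorem 1.2 and Theorem 1.3).

### 1.1. Problem Statement.

Let $\mathcal H$ be a finite-dimensional Hilbert space with a known unit vector $e_0$ and a known orthogonal projector $\Pi$. The input is an unknown unitary $U$ on $\mathcal H$, and the goal is to estimate
$$a=\|\Pi Ue_0\|^2 .$$
A *$(p,T)$-algorithm* has at most $T$ *layers*. In each layer it applies $U$ or $U^\dagger$ to each of at most $p$ disjoint registers. Before, between, and after the layers it may perform any operation that does not depend on $U$. We call $T$ the *query depth*. Our algorithms never use controlled calls, and our lower bounds hold even if these are allowed.

Taking instead the oracle $O_z|i,b\rangle=|i,b\oplus z_i\rangle$ for $z\in\{0,1\}^n$ gives the parallel query model of Jeffery, Magniez, and de Wolf [19]. We write $Q^{p\parallel}(f)$ for the least $T$ such that a $(p,T)$-algorithm computes $f$ with probability at least $2/3$ on every input in its domain.

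### 1.2. Main Result.

Our main technical result writes the probability $a$ into a phase with a query depth that depends neither on the size of the phase nor on the precision. For $\tau>0$ and $0<\delta<1$, put
$$N(\tau,\delta)=\Big\lceil \tau+\sqrt{2\tau L}+L/3\Big\rceil,\qquad L=2\ln(2/\delta).\tag{1}$$

**Theorem 1.1.** *Let $X$ be a finite set. For $x\in X$, let $t_x\in[-\tau,\tau]$ and a projector $\Pi_x$ be known, and put $a_x=\|\Pi_xUe_0\|^2$. Let $N\ge N(\tau,\delta)$. There are unitary circuits with the following guarantees for every $U$ and every unit vector $\sum_x\xi_x|x\rangle$.*

*(i) If $\Pi_x=\Pi$ for all $x$, then one layer of $N$ calls to $U$ and one layer of $N$ calls to $U^\dagger$ map $\sum_x\xi_x|x\rangle\otimes|0\rangle$ to within distance $\delta$ of*
$$\Big(\sum_x\xi_xe^{it_xa}|x\rangle\Big)\otimes g,$$
*where the unit vector $g$ does not depend on $\xi$.*

*(ii) For arbitrary $\Pi_x$, four layers of $N$ calls map the same input to within distance $2\delta$ of $\big(\sum_x\xi_xe^{2it_xa_x}|x\rangle\big)\otimes|0\rangle$.*

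Part (ii) is a constant-depth form of the probability-to-phase conversion of Gilyén, Arunachalam, and Wiebe [14]. Part (i) gives our estimator.

**Theorem 1.2.** *Let $\tau\ge2$ be an integer and $N=\lceil\tau+4\sqrt\tau+3\rceil$. Algorithm 1 makes one layer of $N$ calls to $U$ and one layer of $N$ calls to $U^\dagger$, and outputs $\hat a$ with*
$$\Pr\big[\,|\hat a-a|\le\pi/\tau\,\big]\ge3/4 .$$
*A variant with $N=\tau+O(\sqrt{\tau\log\tau})$ has root mean squared error at most $2/\tau$.*

**Remark 1.1 (The leading constant).** With $\tau$ sequential Grover iterations, the guarantee of [7, Theorem 12] at $a=1/2$ is $\pi/\tau+\pi^2/\tau^2$. Theorem 1.2 matches this worst-case error with a $1+o(1)$ factor more calls. We do not claim that the constant is optimal.

**Remark 1.2 (Two layers are necessary).** One layer needs $\Omega(1/\varepsilon^2)$ calls (Theorem 6.2). Tang and Wright [26] showed that, in large dimension, the quadratic speedup also requires calls to $U^\dagger$. Our algorithm uses a single layer of them.

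### 1.3. Optimal Parallel Estimation and Counting.

With more layers we obtain the full trade-off.

**Theorem 1.3.** *There is a constant $C$ such that, for all $p\ge1$ and $T\ge2$, some $(p,T)$-algorithm satisfies, for every $U$ and with probability at least $2/3$,*
$$|\hat a-a|\le C\,E_{p,T}(a),\qquad\text{where}\quad E_{p,T}(a)=\frac{\sqrt{a(1-a)}}{pT}+\frac1{pT^2}.$$
*Conversely, let $a\le1/2$ and $a<a'\le1$ be rational. A $(p,T)$-algorithm that distinguishes the values $a$ and $a'$ with probability $2/3$, in every dimension, requires $a'-a=\Omega(E_{p,T}(a))$.*

The range $a\ge 1/2$ is symmetric. Thus $p$ processors divide the error of [7] by $p$, up to a constant, for every amplitude and every depth $T\ge2$.

A partial Boolean function is *symmetric* if its domain and its values depend only on the Hamming weight. We write $f_k$ for its value at weight $k$.

**Corollary 1.4.** *For every non-constant partial symmetric function $f$ on $n$ bits and every $p\ge1$,*
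$$Q^{p\parallel}(f)=\Theta\left(1+\max_{k<l:\ f_k\ne f_l}\left(\frac{\sqrt{l(n-k)}}{p\,(l-k)}+\sqrt{\frac{n}{p\,(l-k)}}\right)\right),\tag{2}$$
*where $k$ and $l$ range over the weights in the domain and the constants are absolute.*

We compare (2) with earlier work in two cases.

**Case 1: Total functions.** Here one may take $l=k+1$. The bound was known up to logarithmic factors from Grover and Radhakrishnan [17] and Carolan, Gilani, and Vempati [10]. Corollary 1.4 removes these factors.

**Case 2: Gap majority.** For weights $(1/2\pm\varepsilon)n$, the complexity is $\Theta(1+1/(p\varepsilon))$. The previous upper bound was $O(1/(p\varepsilon)+\log p)$ [23].

Constant depth also suffices for many expectation values at once.

**Theorem 1.5.** *Let $O_1,\dots,O_M$ be known Hermitian operators of norm at most $1$, where $M\ge2$, and let $0<\varepsilon<1$. Put $\sigma^2=M$, or $\sigma^2=\|\sum_jO_j^2\|$ if the operators commute. There is a four-layer algorithm with*
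$$O\Big(\big(1+\sigma\sqrt{\log(M/\varepsilon)}/\varepsilon\big)\log M\Big)$$
*calls that, with probability at least $2/3$, estimates every $\langle Ue_0,O_jUe_0\rangle$ to within $\varepsilon$.*

Up to logarithmic factors, this is the number of calls used by the sequential algorithm of Huggins et al. [18]. The commuting case covers the mean of a random vector in the Euclidean unit ball, studied by Cornelissen, Hamoudi, and Jerbi [12].

**Gate and space considerations.** The query model does not charge for known operations, but those of Algorithm 1 are efficient. If $U$ acts on $q$ qubits, they need $\tau\cdot\mathrm{poly}(q,\log\tau)$ gates and qubits, and depth $\mathrm{poly}(q,\log\tau)$ (Proposition 4.1). Our improvement over [23] is in the number and depth of the calls. Their circuit is simpler outside the calls, since their processors share only an initial GHZ state.

## 2. Preliminaries

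Inner products are antilinear in the first argument. If two unit vectors are at distance at most $\delta$, then the probability of any measurement event differs between them by at most $\delta$.

### 2.1. Fock Space and the Heisenberg Group.

The *Fock space* over $\mathcal H$ is $\mathcal F=\bigoplus_{r\ge0}\mathrm{Sym}^r(\mathcal H)$, where $\mathrm{Sym}^r(\mathcal H)\subseteq\mathcal H^{\otimes r}$ is the space of symmetric tensors. We call $r$ the *particle number* and write $\mathcal F_{\le N}$ for the part with $r\le N$. The *coherent state* of $v\in\mathcal H$ is the unit vector
$$\operatorname{coh}(v)=e^{-\|v\|^2/2}\bigoplus_{r\ge0}\frac{v^{\otimes r}}{\sqrt{r!}} .$$
Its particle number is Poisson with mean $\|v\|^2$. The *vacuum* is $\mathrm{vac}=\operatorname{coh}(0)$. A unitary $R$ on $\mathcal H$ induces the unitary $\Gamma(R)=\bigoplus_rR^{\otimes r}$, and
$$\Gamma(R)\operatorname{coh}(v)=\operatorname{coh}(Rv).\tag{3}$$

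The *creation operator* $b^\dagger(u)$ sends an $r$-tensor to $(r+1)^{-1/2}$ times the sum of the $r+1$ tensors obtained by inserting $u$ at one position. Its adjoint is $b(u)$. The *displacement* $D(u)=\exp(b^\dagger(u)-b(u))$ is unitary, and the displacements generate a representation of the Heisenberg group.

**Fact 2.1 (Weyl relation; see [24, §20]).** For all $u,v\in\mathcal H$,
$$D(u)\operatorname{coh}(v)=e^{-i\operatorname{Im}\langle u,v\rangle}\operatorname{coh}(u+v).$$

**Fact 2.2 (Poisson tail; see [6, Chapter 2]).** If $Y$ is Poisson with mean at most $\tau$, then $\Pr[Y>\tau+\sqrt{2\tau L}+L/3]\le e^{-L}$ for every $L>0$.

### 2.2. Quantum Algorithms.

**Fact 2.3 (Phase estimation [7, Theorem 11]).** Let $t$ range over $J$ points spaced one apart. Measuring $J^{-1/2}\sum_te^{it\phi}|t\rangle$ in the Fourier basis of $\mathbb Z_J$ gives a point $y\in\mathbb R/2\pi\mathbb Z$ within $2\pi/J$ of $\phi$ with probability at least $8/\pi^2$.

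If $\phi$ lies in a known interval of length at most $2$, then moving $y$ to the nearest point of that interval, measured on the circle, does not increase the error.

**Fact 2.4 (Amplification and sequential estimation [7]).** Write $a=(1-\cos\vartheta)/2$ with $\vartheta\in[0,\pi]$.

(i) For odd $m$, the circuit $U_m=\big(U(2e_0e_0^\dagger-I)U^\dagger(I-2\Pi)\big)^{(m-1)/2}U$ makes $m$ calls and satisfies $\|\Pi U_me_0\|^2=(1-\cos m\vartheta)/2$.

(ii) With $O(1/\eta)$ sequential calls one can find $\tilde\vartheta\in[0,\pi]$ such that $|\tilde\vartheta-\vartheta|\le\eta$ with probability at least $0.9$. Only the known reflections need to be controlled.

**Fact 2.5 (Nayak and Wu [22, Corollary 1.2]).** Distinguishing $n$-bit strings of weight $k$ from those of weight $l>k$ takes $\Omega\big(\sqrt{n/(l-k)}+\sqrt{j(n-j)}/(l-k)\big)$ quantum queries, where $j\in\{k,l\}$ is the weight farther from $n/2$.

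**Fact 2.6 (Sparse Hamiltonian simulation [5]).** Let $A$ be a Hermitian matrix on $\ell$ qubits with at most $d$ nonzero entries per row, each of modulus at most $d$. Suppose their positions and values are computable in polynomial time. Then $e^{iA}$ can be implemented to error $\eta$ with $\mathrm{poly}(\ell,d,\log(1/\eta))$ gates.

## 3. Our Techniques

Phase estimation can be run in parallel when an eigenvector is available: a GHZ state collects one phase from each processor [15]. In amplitude estimation the eigenvectors of the Grover iterate are unknown. Oshio, Wada, and Yamamoto [23] therefore let each processor approximate a phase proportional to $a$ by quantum signal processing, and return its workspace to the initial state. The errors of the $p$ processors add up, so each is made accurate to about $1/p$. The degree of this approximation is the source of their $\log p$ term.

### 3.1. The Construction.

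*Does the workspace have to be cleaned at all?* Interference between the branches of a control register requires only that every branch leave the same state in the workspace. That state may depend on $U$. We arrange this exactly, with no polynomial approximation.

#### 3.1.1. Turning the oracle into a translation.

Let $w=U^\dagger\Pi Ue_0$, so that $\langle e_0,w\rangle=a$. For $|\lambda|=1$, the unitary
$$R_\lambda=U^\dagger\big(I+(\lambda-1)\Pi\big)U$$
costs one call to $U$ and one to $U^\dagger$. For every $\alpha\in\mathbb C$,
$$R_\lambda(\alpha e_0)=\alpha e_0+\alpha(\lambda-1)\,w.\tag{4}$$
If we vary $\alpha$ and $\lambda$ while keeping $\alpha(\lambda-1)$ fixed, then all the known vectors $\alpha e_0$ are translated by the same unknown vector. For $t\in[-\tau,\tau]$ we take
$$\alpha_t=-\frac{\tau+it}{\sqrt{2\tau}},\qquad \lambda_t=-\frac{\tau-it}{\tau+it}.$$
Since $\lambda_t-1=-2\tau/(\tau+it)$, we have
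$$|\lambda_t|=1,\qquad\alpha_t(\lambda_t-1)=\sqrt{2\tau},\qquad|\alpha_t|^2=\frac{\tau^2+t^2}{2\tau}\le\tau.\tag{5}$$

#### 3.1.2. Reading off the phase.

In Fock space the known part $\alpha_te_0$ can be removed by a displacement. Define
$$W_t=D(-\alpha_te_0)\,\Gamma(R_{\lambda_t})\,D(\alpha_te_0).$$
Displacements compose only up to a phase, and here that phase is $ta$:
$$W_t\,\mathrm{vac}=e^{ita}\operatorname{coh}\big(\sqrt{2\tau}\,w\big).\tag{6}$$
The coherent state on the right does not depend on $t$. The only factor of $W_t$ that involves $U$ acts on all particles in parallel, and on average there are at most $\tau$ particles.

Phases produced by conditional displacements and rotations of an oscillator are familiar from geometric phase gates [25, 27]. Encoding a vector in a multimode coherent state is standard in quantum communication [2]. Truncating a superposition over the number of queries appears in Cleve et al. [11]. The step we add is the choice (5), which makes the residual state common to all branches for every black box $U$.

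Two things remain: to prove (6), and to realize $W_t$ with $N$ calls per layer on finite-dimensional registers.

### 3.2. Proof of eq. (6).

Write $\alpha=\alpha_t$. By Fact 2.1 and (3)–(5),
$$\Gamma(R_{\lambda_t})D(\alpha e_0)\,\mathrm{vac}=\operatorname{coh}\big(\alpha e_0+\sqrt{2\tau}\,w\big).$$
Since $\bar\alpha\sqrt{2\tau}=-\tau+it$ and $\langle e_0,w\rangle=a$ is real,
$$\operatorname{Im}\big\langle-\alpha e_0,\ \alpha e_0+\sqrt{2\tau}\,w\big\rangle=\operatorname{Im}\big(-|\alpha|^2+(\tau-it)a\big)=-ta.$$
A second application of Fact 2.1 gives (6). ∎

### 3.3. Proof of Theorem 1.1.

Let $\Gamma_N(R)$ act as $R^{\otimes r}$ on $\mathrm{Sym}^r(\mathcal H)$ for $r\le N$, and as the identity for $r>N$. Let $\widetilde W_t$ be $W_t$ with $\Gamma$ replaced by $\Gamma_N$.

**Claim 3.1.** *For $|t|\le\tau$, we have $\|\widetilde W_t\,\mathrm{vac}-e^{ita}\operatorname{coh}(\sqrt{2\tau}\,w)\|\le\delta$.*

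*Proof.* The unitaries $\Gamma(R_{\lambda_t})$ and $\Gamma_N(R_{\lambda_t})$ agree on $\mathcal F_{\le N}$. By (1), (5), and Fact 2.2, the component of $\operatorname{coh}(\alpha_te_0)$ orthogonal to $\mathcal F_{\le N}$ has norm at most $e^{-L/2}=\delta/2$. Hence $\|\widetilde W_t\,\mathrm{vac}-W_t\,\mathrm{vac}\|\le\delta$, and the claim follows from (6). ∎

**Bounding the error.** For part (i), start the workspace in the vacuum and apply $\widetilde W_{t_x}$ controlled on $x$. The errors for different $x$ are orthogonal, so Claim 3.1 gives the statement with $g=\operatorname{coh}(\sqrt{2\tau}\,w)$.

For part (ii), apply $\widetilde W_{-t_x}^\dagger\widetilde W_{t_x}$ controlled on $x$, with both factors built from $\Pi_x$. Then
$$\big\|\widetilde W_{-t_x}^\dagger\widetilde W_{t_x}\mathrm{vac}-e^{2it_xa_x}\mathrm{vac}\big\|=\big\|\widetilde W_{t_x}\mathrm{vac}-e^{2it_xa_x}\widetilde W_{-t_x}\mathrm{vac}\big\|\le2\delta,$$
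because by Claim 3.1 the two vectors on the right are within $\delta$ of the same vector.

**Reducing to finite dimension.** A displacement maps a known finite-dimensional subspace onto another one. Also, $\Gamma_N(R)\psi-\psi\in\mathcal F_{\le N}$ for all $R$ and $\psi$. By induction over the steps of the circuit, the workspace after each step lies in a finite-dimensional subspace that does not depend on $U$. Let $V$ be the sum of $\mathcal F_{\le N}$ and these subspaces, over all steps and all $x$. Replace each displacement by a unitary of $V$ that agrees with it on the subspace to which it is applied. The output does not change.

**Counting the calls.** Use a counter and $N$ copies of $\mathcal H$. For $r\le N$, store $\psi\in\mathrm{Sym}^r(\mathcal H)$ as $|r\rangle\otimes\psi\otimes e_0^{\otimes(N-r)}$. Store the orthogonal complement of $\mathcal F_{\le N}$ in $V$ in the nonzero states of an extra register, with the counter at $0$. Now do the following.

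1. Apply $U$ to all $N$ copies.
2. Controlled on $x$ and $r$, apply $I+(\lambda_{t_x}-1)\Pi_x$ to the first $r$ copies.
3. Apply $U^\dagger$ to all $N$ copies.

On the unused copies the two calls cancel, so these steps implement $\Gamma_N(R_{\lambda_{t_x}})$. The inverse is obtained by conjugating the phase. Part (i) therefore has two layers and part (ii) has four. ∎

## 4. A Two-Layer Estimator

> **Algorithm 1.** Two-layer amplitude estimation
>
> **Input:** access to $U$ and $U^\dagger$, and an integer $\tau\ge2$. Let $N=\lceil\tau+4\sqrt\tau+3\rceil$.
>
> **Output:** an estimate $\hat a\in[0,1]$.
>
> 1. Prepare $(2\tau)^{-1/2}\sum_{t=-\tau}^{\tau-1}|t\rangle\otimes\mathrm{vac}$.
> 2. Controlled on $t$, apply $D(\alpha_te_0)$.
> 3. Apply $\Gamma_N(R_{\lambda_t})$ as in Section 3.3.
> 4. Controlled on $t$, apply $D(-\alpha_te_0)$.
> 5. Measure the first register in the Fourier basis to obtain $y\in\mathbb R/2\pi\mathbb Z$. Return the point of $[0,1]$ nearest to $y$.

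### 4.1. Getting an estimate.

*Proof of Theorem 1.2.* For $\delta=1/20$ we have $L<7.4$ in (1), so $N\ge N(\tau,\delta)$. By Theorem 1.1(i) and Fact 2.3 with $J=2\tau$, the error is at most $\pi/\tau$ with probability at least $8/\pi^2-1/20>0.76$.

For the variant, take $\delta=\tau^{-2}$ and $N=N(\tau,\delta)$. In step 1 use the sine state [9], with amplitudes $\xi_t=\tau^{-1/2}\cos(\pi t/2\tau)$. Since $\xi_{-\tau}=0$, the Fourier measurement of the ideal state satisfies
$$\mathbb E\cos(y-a)=\sum_{t=-\tau}^{\tau-2}\xi_t\xi_{t+1}=\cos\frac{\pi}{2\tau}.$$
The error $|\hat a-a|$ is at most $1$ and at most the circular distance from $y$ to $a$. Hence $0.9\,|\hat a-a|^2\le2-2\cos(y-a)$. The mean squared error is therefore at most $(\pi/2\tau)^2/0.9+\delta<4/\tau^2$. ∎

### 4.2. Getting a shallow circuit.

**Proposition 4.1.** *Let $U$ act on $q$ qubits, let $e_0$ be the all-zero string, and let $\Pi$ test one qubit. If $\tau$ is a power of two, then the first guarantee of Theorem 1.2 is achieved with the same calls and $\tau\cdot\mathrm{poly}(q,\log\tau)$ further one- and two-qubit gates, arranged in depth $\mathrm{poly}(q,\log\tau)$.*

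*Proof.* We split the workspace into small blocks and route their particles to the $N$ query registers.

**Splitting into blocks.** Use $\tau$ copies of $\mathcal F$, each with displacement parameter $\beta=\alpha_t/\sqrt\tau$ and the same $\lambda_t$. These are the parameters of (6) for the pair $(1,t/\tau)$ in place of $(\tau,t)$. So each block contributes the phase $e^{ita/\tau}$ and a state independent of $t$. We have $|\beta|\le1$, and the total particle number at the query step is still Poisson with mean at most $\tau$. Thus any unitary that acts correctly whenever there are at most $N$ particles in total causes error at most $1/20$, as in Claim 3.1. A tree of CNOT gates distributes copies of $t$ and erases them at the end.

**Implementing a displacement.** Let $G=b^\dagger(\pm\beta e_0)-b(\pm\beta e_0)$, and let $G_h$ be its compression to at most $h$ particles. In the ideal circuit, $e^G$ acts on a state $\operatorname{coh}(v)$ with $\|v\|\le1$. By Duhamel's formula,
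$$\big\|(e^G-e^{G_h})\operatorname{coh}(v)\big\|\le\max_{0\le s\le1}\big\|(G-G_h)e^{sG}\operatorname{coh}(v)\big\|.$$
The state $e^{sG}\operatorname{coh}(v)$ is coherent up to a phase, and its particle number $Y$ has mean at most $4$. The operator $G-G_h$ vanishes on states with fewer than $h$ particles. So the right side is $O\big((\mathbb E[(Y+1)\mathbf 1_{Y\ge h}])^{1/2}\big)=O(2^{-h})$. For a suitable $h=O(\log\tau)$, replacing all $2\tau$ displacements by $e^{G_h}$ costs error at most $0.005$.

Store a block as a counter and $h$ slots of $q$ qubits. The insertion formula of Section 2.1 defines $G_h$ on all tensors of length at most $h$, and this operator preserves the symmetric ones. In the computational basis it has at most $2h$ nonzero entries per row. They have modulus at most $\sqrt h$ and are efficiently computable from the row and from $t$. By Fact 2.6, $e^{G_h}$ can be implemented to error $1/\mathrm{poly}(\tau)$ with $\mathrm{poly}(q,\log\tau)$ gates. All blocks run in parallel.

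**Routing the queries.** Give each of the $\tau h$ slots a flag saying whether it is occupied. Move the occupied slots to the front with Batcher's sorting network [3], which has depth $O(\log^2(\tau h))$. Each comparator records its decision in a fresh qubit. Apply the three query steps of Section 3.3 to the first $N$ slots, with the phase gates controlled on the flags. The flags do not change, so running the network backwards restores the order and erases the records. This acts correctly when there are at most $N$ particles.

Choose the gate precision so that the remaining errors total at most $0.005$. The success probability is then at least $0.76-0.01=3/4$. ∎

## 5. Bounds for Deeper Circuits and Special Problems

### 5.1. The upper bound in Theorem 1.3.

Run constantly many copies of Algorithm 1 side by side and take the median. For an absolute constant $C_0$, this is a $(p,2)$-algorithm $\mathsf A$ with error at most $C_0/p$ with probability at least $0.9$. (For $p\le C_0$, any output in $[0,1]$ will do.) This proves the theorem when $T$ is bounded by a constant.

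Otherwise, choose a positive multiple $K$ of $8$ with $K=\Theta(T)$, small enough that the following two stages fit in $T$ layers. The first stage uses Fact 2.4(ii) to find $\tilde\vartheta$ with $|\tilde\vartheta-\vartheta|\le1/(16K)$. Replacing $\Pi$ by $I-\Pi$ if necessary, we may assume that $\tilde\vartheta\le\pi/2$. The second stage runs $\mathsf A$ on $U_m$ for an odd $m\le2K$. It takes $2m$ layers and estimates
$$F(\vartheta)=(1-\cos m\vartheta)/2$$
to within $C_0/p$. With probability at least $0.8$ both stages succeed, which we now assume.

Below we choose $m$ and an interval $\mathcal I\ni\vartheta$ on which $F$ is monotone. We let $\hat\vartheta\in\mathcal I$ be the point where $F$ is closest to the estimate, and output $\hat a=(1-\cos\hat\vartheta)/2$. Then $|F(\hat\vartheta)-F(\vartheta)|\le C_0/p$.

**Small angles.** Suppose that $\tilde\vartheta<\pi/(4K)$. Take $m=K-1$ and $\mathcal I=[0,1/K]$. On this interval,
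$$\frac{dF}{da}=\frac{m\sin m\vartheta}{\sin\vartheta}\ge\frac{2m^2}{\pi}.$$
Hence $|\hat a-a|\le\pi C_0/(2pm^2)=O(1/(pT^2))$.

**Other angles.** Suppose that $\pi/(4K)\le\tilde\vartheta\le\pi/2$. By Lemma A.1, there is an odd $m\in[K/4,2K]$ with $\sin^2m\tilde\vartheta\ge1/8$. Let $\mathcal I$ be the interval of radius $1/(16K)$ around $\tilde\vartheta$. Every $\phi\in\mathcal I$ has $|\sin m\phi|\ge1/\sqrt8-1/8>1/5$, and so $|F'(\phi)|\ge K/40$. Therefore $|\hat\vartheta-\vartheta|\le\eta:=40C_0/(pK)$. By Taylor's theorem,
$$|\hat a-a|\le\frac{\sin\vartheta}{2}\,\eta+\frac{\eta^2}4=\sqrt{a(1-a)}\;\eta+\frac{\eta^2}{4}=O\big(E_{p,T}(a)\big).\qquad∎$$

### 5.2. The upper bound in Corollary 1.4.

Let $B$ be a known unitary that prepares the uniform superposition on $\{1,\dots,n\}$, and put
$$U_z=O_z(B\otimes I),\qquad\Pi=I\otimes|1\rangle\langle1|.\tag{7}$$
A call to $U_z$ or $U_z^\dagger$ costs one query, and $a=|z|/n$. Compute $\hat a$ by Theorem 1.3. Output $f_j$ for any weight $j$ in the domain with $|\hat a-j/n|\le CE_{p,T}(j/n)$. The true weight qualifies with probability at least $2/3$. If two weights $k<l$ both qualify, then
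$$\frac{l-k}n\le2C\left(\frac{\sqrt{l(n-k)}}{npT}+\frac1{pT^2}\right),$$
because $k(n-k)$ and $l(n-l)$ are at most $l(n-k)$. When $T$ is a large constant times the expression in (2), this fails for every pair with $f_k\ne f_l$. So all qualifying weights give the same answer. ∎

### 5.3. Proof of Theorem 1.5.

We follow the gradient method of Jordan [20], as used in [12, 14, 18], with Theorem 1.1(ii) as the phase oracle. Assume $\sigma>0$, since otherwise all the operators vanish. Put $\psi=Ue_0$, $\mu_j=\langle\psi,O_j\psi\rangle$, and $J=\lceil2\pi/\varepsilon\rceil$. Let $x$ be uniform on the grid
$$X=\{-\tfrac{J-1}2,-\tfrac{J-3}2,\dots,\tfrac{J-1}2\}^M,$$
and put $H_x=\sum_jx_jO_j$. The state
$$|X|^{-1/2}\sum_xe^{i\langle\psi,H_x\psi\rangle}|x\rangle\tag{8}$$
is a product state. By Fact 2.3, measuring it estimates each $\mu_j$ to within $\varepsilon$ with probability at least $8/\pi^2$.

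We first claim that, for every integer $s\ge1$,
$$\mathbb E_x\langle\psi,H_x^{2s}\psi\rangle\le(s\sigma^2J^2)^s.\tag{9}$$
The $x_j$ are independent and symmetric, and their even moments are at most those of a centered Gaussian of variance $J^2/4$. So for real $o_1,\dots,o_M$,
$$\mathbb E\Big(\sum_jx_jo_j\Big)^{2s}\le(2s-1)!!\,\Big(\frac{J^2}{4}\sum_jo_j^2\Big)^s\le\Big(sJ^2\sum_jo_j^2\Big)^s.$$
In the commuting case, (9) follows by simultaneous diagonalization. In general, expand $H_x^{2s}$. Each word in the $O_j$ has norm at most $1$, and each monomial in the $x_j$ has nonnegative expectation. Thus the left side of (9) is at most $\mathbb E(\sum_jx_j)^{2s}$, which gives (9) with $\sigma^2=M$.

Put $\Lambda=2J\sigma\sqrt s$, and let $\bar H_x$ be $H_x$ with its eigenvalues clipped to $[-\Lambda,\Lambda]$. Clipping changes a real number $y$ by at most $y^{2s}/\Lambda^{2s-1}$. By (9), for a suitable $s=O(\log(M/\varepsilon))$,
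$$\mathbb E_x\big|\langle\psi,(H_x-\bar H_x)\psi\rangle\big|\le\Lambda4^{-s}\le10^{-4}.$$
Since $|e^{i\phi}-e^{i\phi'}|^2\le2|\phi-\phi'|$, replacing $H_x$ by $\bar H_x$ moves the state (8) by less than $0.02$.

Let $A_x=(I+\bar H_x/\Lambda)/2$, and define the projector
$$\Pi_x=\begin{pmatrix}A_x&\sqrt{A_x(I-A_x)}\\ \sqrt{A_x(I-A_x)}&I-A_x\end{pmatrix}$$
on $\mathbb C^2\otimes\mathcal H$. For the oracle $I\otimes U$ and the start vector $|0\rangle\otimes e_0$, we have $a_x=\langle\psi,A_x\psi\rangle$. Apply Theorem 1.1(ii) with $t_x=\tau=\Lambda$ and $\delta=0.01$. It produces the phases
$$e^{2i\Lambda a_x}=e^{i\Lambda}e^{i\langle\psi,\bar H_x\psi\rangle}.$$
So four layers of $O(1+\Lambda)$ calls prepare (8) to within $0.04$, up to a global phase. Each coordinate is then estimated correctly with probability more than $3/4$. Run $O(\log M)$ copies side by side and take coordinatewise medians. ∎

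## 6. Tightness of Theorem 1.2 and Theorem 1.3

The matching lower bounds follow from known methods. We include the proofs to cover all parameter ranges.

**Theorem 6.1.** *A $(p,T)$-algorithm that distinguishes $n$-bit strings of weight $k$ from those of weight $l>k$ with probability $2/3$ has*
$$T=\Omega\left(\frac{\sqrt{l(n-k)}}{p\,(l-k)}\right)\qquad\text{and}\qquad T=\Omega\left(\sqrt{\frac n{p\,(l-k)}}\right).$$

*Proof.* For both $j=k$ and $j=l$ we have $l(n-k)\le j(n-j)+n(l-k)$. The algorithm makes at most $pT$ queries, so the first bound follows from Fact 2.5.

The second bound is the hybrid argument [4, 28]. By complementing all bits if necessary, assume $n-k\ge n/2$. Defer all measurements and fix $z$ of weight $k$. Let $\psi_s$ be the state before layer $s$ on input $z$. Let $Z$ be a uniformly random set of $l-k$ zeros of $z$, and let $P_Z$ project onto the basis states in which some query index lies in $Z$. A union bound gives
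$$\mathbb E_Z\|P_Z\psi_s\|^2\le\frac{p(l-k)}{n-k}\le\frac{2p(l-k)}n.$$
Flipping the bits in $Z$ changes the final state by at most $2\sum_s\|P_Z\psi_s\|$. For some $Z$ this is at most $2T\sqrt{2p(l-k)/n}$, and correctness requires it to be at least $1/3$. ∎

Together with the trivial bound $T\ge1$, this completes the proof of Corollary 1.4. For the converse in Theorem 1.3, choose $n$ so that $k=an$ and $l=a'n$ are integers, and use (7). Since $l(n-k)\ge a(1-a)n^2$, Theorem 6.1 gives both $a'-a=\Omega(\sqrt{a(1-a)}/(pT))$ and $a'-a=\Omega(1/(pT^2))$.

It remains to show that the restriction $T\ge2$ is needed. We compare purifications, in the spirit of Tang and Wright [26].

**Theorem 6.2.** *Let $0<\varepsilon\le1/8$. A $(p,1)$-algorithm that estimates $a$ to within $\varepsilon$ with probability $2/3$, in every dimension, has $p\ge1/(1600\,\varepsilon^2)$.*

*Proof.* Use (7), with independent bits satisfying $\mathbb E(-1)^{z_i}=\pm\eta$, where $\eta=4\varepsilon$. As $n\to\infty$, the value $a$ concentrates at $1/2\mp2\varepsilon$. So for large $n$ the algorithm identifies the sign with probability at least $0.6$. The average states $\rho_+$ and $\rho_-$ after the queries must then have trace distance at least $1/5$.

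Write the answer qubits in the Hadamard basis. The layer of queries, controlled or not, is then diagonal. The state after it is
$$\sum_{|S|\le p}(-1)^{\sum_{i\in S}z_i}\,\psi_S,$$
where the vectors $\psi_S$ are mutually orthogonal and do not depend on $z$. Hence
$$\rho_\pm=\sum_{S,S'}(\pm\eta)^{|S\triangle S'|}\,\psi_S\psi_{S'}^\dagger .$$
Put $u_\pm=\pm\eta|0\rangle+\sqrt{1-\eta^2}\,|1\rangle$. Let $u_\pm^S$ be the $n$-qubit product state with $u_\pm$ at the positions in $S$ and $|0\rangle$ elsewhere. Then $\sum_S\psi_S\otimes u^S_\pm$ purifies $\rho_\pm$. The two purifications have inner product
$$\sum_S\|\psi_S\|^2(1-2\eta^2)^{|S|}\ge(1-2\eta^2)^p.$$
The trace distance is therefore at most $\sqrt{1-(1-2\eta^2)^{2p}}\le2\eta\sqrt p=8\varepsilon\sqrt p$, which proves the bound. ∎

## 7. Conclusion and Open Problems

The quadratic speedup of amplitude estimation needs only one parallel application of $U$ and one of $U^\dagger$. Combining this with amplitude amplification gives the optimal error for every width and every depth of at least two, and the parallel query complexity of all symmetric Boolean functions.

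We leave three questions open. What is the optimal leading constant at depth two? Can Theorem 1.5 be achieved with two layers? Finally, our circuit routes particles between processors. Can constant depth and $O(1/\varepsilon)$ calls be achieved when each processor makes a constant number of calls and the processors share only an initial entangled state?

## Appendix A. Auxiliary Lemma

**Lemma A.1.** *Let $K$ be a positive multiple of $8$, and let $\pi/(4K)\le\vartheta\le\pi/2$. Then some odd $m\in[K/4,2K]$ satisfies $\sin^2m\vartheta\ge1/8$.*

*Proof.* Put $\phi=2\vartheta\in[\pi/(2K),\pi]$. Summing a geometric series gives
$$\frac1K\sum_{m=1,3,\dots,2K-1}\sin^2m\vartheta=\frac{1-S}2,\qquad S=\frac{\sin2K\phi}{2K\sin\phi},$$
where $S=-1$ at $\phi=\pi$. If $\phi\le\pi-\pi/(2K)$, then $\sin\phi\ge\sin(\pi/2K)\ge1/K$, so $S\le1/2$. Otherwise $\sin2K\phi\le0$, so $S\le0$. In both cases the average is at least $1/4$.

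The $K/8$ odd numbers below $K/4$ contribute at most $1/8$ to the average. The remaining terms therefore contribute at least $1/8$, and so one of them has $\sin^2m\vartheta\ge1/8$. ∎
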